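\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Superpatterns of length $(1/4+o(1))k^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$k$-superpattern} is a permutation that contains every permutation of length $k$ as a pattern. Eriksson, Eriksson, Linusson and W\"astlund found permutations of length $(1/4+o(1))k^2$ that contain almost all of these patterns, and conjectured that containing all of them requires length $(1/2+o(1))k^2$, the length of Miller's construction. We prove that there are $k$-superpatterns of length $(1/4+o(1))k^2$. This is the bound that Alon's conjecture on random permutations would give. Our superpatterns are patchworks of slightly rotated lattices. The main ingredient is a procedure, working on many scales, that steers the clustered part of an arbitrary pattern into a fixed set of negligible area.
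\end{abstract}

\section{Introduction}

A permutation $\sigma\in S_n$ \emph{contains} $\pi\in S_k$ if some $k$ entries of $\sigma$ appear in the same relative order as the entries of $\pi$. We call $\sigma$ a \emph{$k$-superpattern} if it contains every $\pi\in S_k$, and we write $\spn(k)$ for the least length of a $k$-superpattern. The problem of estimating $\spn(k)$ was posed by Arratia~\cite{Arratia} in 1999. See Engen and Vatter~\cite{EV} for a survey of this and related problems.

Arratia showed that $(1/e^2+o(1))k^2\le\spn(k)\le k^2$, and conjectured that the lower bound is the truth. Chroman, Kwan and Singhal~\cite{CKS} refuted this by raising the constant to $1.000076/e^2$. In the other direction, Eriksson, Eriksson, Linusson and W\"astlund~\cite{EELW} obtained $(2/3+o(1))k^2$ and conjectured that $\spn(k)=(1/2+o(1))k^2$. Miller~\cite{Miller} then proved $\spn(k)\le(k^2+k)/2$, which Engen and Vatter~\cite{EV} sharpened to $\lceil(k^2+1)/2\rceil$. The constant $1/2$ has remained the best in the literature (see for example~\cite{ADT}). Hunter~\cite{Hunter} proved that it is optimal for words over an alphabet of size $(1+o(1))k$, which is the setting of Miller's construction.

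There were two reasons to suspect that $1/4$ might be attainable. First, it is shown in~\cite{EELW} that length $(1/4+o(1))k^2$ suffices to contain \emph{almost all} $\pi\in S_k$. Second, Alon (see~\cite{Arratia}) conjectured that a random permutation of length $(1/4+o(1))k^2$ is typically a $k$-superpattern. A shorter random permutation typically misses even the increasing pattern. The best published result towards this conjecture, by He and Kwan~\cite{HK}, requires length of order $k^2\log\log k$. We show that the constant $1/4$ can indeed be attained.

\begin{thm}\label{thm:main}
There are $k$-superpatterns of length $(1/4+o(1))k^2$.
\end{thm}

In particular, the conjecture of Eriksson, Eriksson, Linusson and W\"astlund is false, and Hunter's theorem does not extend to permutations.

Here is an informal description of the proof. As in~\cite{EELW}, we start with a square grid, rotated very slightly so that its columns increase and its rows decrease. If we trace $\pi$ from left to right in this grid, we need a new column only at a descent. If we trace it from bottom to top, we need a new row only when we move to the right. So a typical $\pi$ uses about $k/2$ columns and $k/2$ rows. To treat all patterns alike, we assemble the plane from square patches of the unit lattice, each with a random translation and a random sense of rotation. (Miller's argument also mixes the two directions and averages over a shift.) A step between two prescribed patches then has average length about $1/2$, whatever $\pi$ is.

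The difficulty is that the patches cannot be prescribed: where a point lands depends on the lengths of all earlier steps. If $\pi$ is well spread at the scale of the patches, these lengths average out quickly enough for us to plan positions in advance. If $\pi$ is clustered at that scale, they do not. We therefore use very different patch sizes in different vertical strips. Essentially the only points that still cause trouble are those which are clustered at many scales. We steer them into \emph{traps}, which are dense patches of very small total area. The idea of treating exceptional structures with a small additional piece of the host comes from Alon's work on universal graphs~\cite{Alon}, and a division of $\pi$ into structured and unstructured parts also underlies~\cite{HK}. In our case the two parts are interleaved, so they must share the same rows and columns.

Steering requires spare room, and we cannot afford new spare room at every scale. Instead we reuse it. To move a cluster sideways, we take horizontal room from points on one side of it and give it to points on the other side. Points that lose horizontal room are compensated with vertical room, according to a smooth convex function. The first-order terms cancel, so a move has only a second-order cost. This cost is covered by the room released when the cluster enters a trap.

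Section~\ref{sec:main} gives the construction and reduces Theorem~\ref{thm:main} to one lemma, which is proved in Sections~\ref{sec:shifts} to~\ref{sec:traps}. We use two standard results. McDiarmid's inequality~\cite{McD} says that a function of $n$ independent random variables, each of which can change it by at most $c$, exceeds its mean by $t$ with probability at most $\exp(-2t^2/(nc^2))$. The Erd\H{o}s--Szekeres theorem~\cite{ES} says that the lengths of the longest increasing and longest decreasing subsequences of a permutation in $S_n$ have product at least $n$.

\section{Upper-bounding the length of a superpattern}\label{sec:main}

Fix an integer $q\ge1000$ and put
\[
\eps=1/q,\qquad D=q^2,\qquad E=D+1,\qquad m=Eq.
\]
We will construct a $k$-superpattern of length at most $(1/4+20\eps)k^2$ for large $k$. Let $d$ be a perfect square that is sufficiently large in terms of $\eps$. Implicit constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $\eps$, but not on $d$ or $k$. Distances in the plane are measured in the maximum norm. Define
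\[
\ell=d^{600},\quad \nu=\ell^m,\quad \rho=\frac1{\nu d^7},\quad J=\frac m\rho,\quad \eta=\frac1{\nu d^{11}},\quad
\Gamma_1=\nu^{10},\quad \Gamma_{i+1}=\Gamma_i^{14},\quad T=\Gamma_{2m+1}^2.
\]
Note that $J\le \nu^2$ and $T=d^{O(1)}$. There will be $J$ \emph{levels}, with associated lengths
\[
B_j=k/T^{5^j},\qquad w_j=k/T^{4\cdot5^j},\qquad w_{j,i}=w_{j,m+i}=\ell^{m-i}w_j\quad(1\le i\le m).
\]
The $m$ numbers $w_{j,i}$ are the \emph{scales} of level $j$. We have $B_j\ge T^2w_j$ and $w_j\ge TB_{j+1}$. Since $\spn$ is nondecreasing, we may assume that $k$ is a large multiple of $T^{5^{J+1}}$. Each of these lengths is $k$ divided by a power of $d$, so the smaller ones divide the larger ones.

\head{The host.} Level $j$ has $2m$ \emph{stages} $(j,i)$. For stage $(j,i)$, tile the plane with the standard grid of half-open squares of side $w_{j,i}$. The \emph{period} of the stage is $\Gamma_{i+1}w_j$. A \emph{cell} is the union of all translates of one square by multiples of the period in the two coordinate directions. So the cells of a stage form a discrete torus.

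If $i\le m$, we speak of a \emph{lattice stage}, and each cell carries a symbol $(\varphi,\psi,o)$ with $\varphi,\psi\in\eps\Z/\Z$ and $o\in\{-1,1\}$. If $i>m$, we speak of a \emph{trap stage}, and at most a $2\eta$ fraction of the cells are \emph{marked}. The symbols and marks are fixed once and for all in Lemma~\ref{lem:array}.

Divide the plane into vertical \emph{zones} of width $(1/2+8\eps)k/T$, and give them \emph{types} $(j,i)\in[J]\times[m]$ in cyclic order. To \emph{widen} a zone is to extend it on each side by $\eps$ times its width. Let $N=(1/2+10\eps)k$. The host is the disjoint union of the following subsets of $[0,N]^2$, called \emph{sheets}.
\begin{itemize}
\item Each cell of a lattice stage $(j,i)$, with symbol $(\varphi,\psi,o)$, gives a sheet. It consists of the points of $(\varphi,\psi)+\Z^2$ that lie within $4\eps w_{j,i}$ of the cell and in a widened zone of type $(j,i)$.
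\item One auxiliary sheet consists of the points of $(\eps\Z)^2$ that have a coordinate in $D\Z$, or lie within $dw_{j,i}$ of a marked cell of some trap stage $(j,i)$.
\end{itemize}
Order the host horizontally by $x$-coordinate and vertically by $y$-coordinate. Break ties first by a fixed order of the sheets. Within the sheet of a cell, break horizontal ties by increasing $oy$ and vertical ties by increasing $-ox$. Within the auxiliary sheet, break ties arbitrarily. The two orders define a permutation $\sigma$.

The sheets of cells have at most $(1+20\eps)N^2$ points in total, since $(1+2\eps)(1+8\eps)^2<1+19\eps$ and boundary effects are negligible. The auxiliary sheet has at most $(2q/D+O(J\eta d^2))N^2\le3\eps N^2$ points. So $\sigma$ has length at most $(1/4+20\eps)k^2$.

\head{The pattern.} Fix $\pi\in S_k$, viewed as the set of points $(t,\pi(t))$. An \emph{$x$-step} is a pair $(p,p')$ of points with consecutive positions, and a \emph{$y$-step} is a pair with consecutive values, both in increasing order. An \emph{$x$-interval of length $w$} is the set of points with positions in $\{aw+1,\dots,(a+1)w\}$, for some integer $a$. We define $y$-intervals in the same way using values. Intervals of length $B_j$, in either direction, are \emph{$j$-blocks}. A \emph{$w$-box} is the intersection of an $x$-interval and a $y$-interval of length $w$. It is \emph{heavy} if it has at least $w/d$ points. An interval of length $w$ contains at most $d$ heavy $w$-boxes.

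The $x$-intervals of length $k/T$ are called \emph{strips}. We match them with $T$ consecutive zones, starting with one of the first $mJ$ zones to the right of the origin. This choice is made below. If the strip of a point $p$ is matched with a zone of type $(j,i)$, then $p$ has \emph{type} $(j,i)$ and \emph{level} $j$. We call $p$ \emph{crowded} if its $w_{j,i}$-box is heavy. Any other level is \emph{good} for $p$ if $p$ lies in heavy boxes at two or more scales of that level. Let $g_j(p)$ be the number of good levels for $p$ that are at least $j$.

Every point will eventually receive two \emph{phases} in $\eps\Z/\Z$, in one of two ways. It may be assigned a cell of the stage given by its type, and take the phases $\varphi,\psi$ of that cell. Or it may be declared \emph{private}, in which case $(t,\pi(t))$ has phases $\eps t$ and $\eps\pi(t)$.

A step whose endpoints both have phases has a \emph{cost}. Suppose first that the endpoints have the same cell, with sign $o$. An $x$-step $(p,p')$ then costs $0$ if $o(\pi(t')-\pi(t))>0$, and a $y$-step costs $0$ if $o(t'-t)<0$, where $t,t'$ are the positions of $p,p'$. Otherwise the step costs $1$. If the endpoints do not have the same cell, the cost is the number in $(0,1]$ congruent to the phase of $p'$ minus the phase of $p$. Here we use first phases for $x$-steps and second phases for $y$-steps. A step between two private points costs $\eps$.

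\head{Schedules.} A \emph{schedule} gives each point $p$ real coordinates $X(p),Y(p)$ and two \emph{loads}, which measure the room set aside after $p$ in each direction:
\begin{align*}
a(p)&=\eps+\tau_x(p)+\theta(p)+s(p),\\
b(p)&=\eps+\tau_y(p)+\theta(p)+\Psi(s(p))+v(p).
\end{align*}
Here $\tau_x(p),\tau_y(p)\in[0,1]$ are the \emph{allowances} of the steps starting at $p$. We call $\theta(p)\in[0,2\eps]$ the \emph{reserve}, $s(p)\in(0,E+1)$ the \emph{state}, and $v(p)\in[0,E]$ the \emph{savings} of $p$. Finally,
\[
\Psi(s)=E\max\{2-2s/\eps,\,0\}^2 .
\]
This function is nonincreasing and has an $O(1)$-Lipschitz derivative. It satisfies $\Psi(\eps)=0$, and $\Psi(s)\ge E$ for $s\le\eps/2$. All loads lie between $\eps$ and $O(1)$. The \emph{gap} of an $x$-step $(p,p')$ is $X(p')-X(p)-a(p)$, and similarly for $y$-steps.

Some crowded points will be declared \emph{captured}. A point is \emph{active} if it is crowded, is not captured, and has $\eps/2<s(p)<E$. A schedule is \emph{$j$-ready} if the following conditions hold.
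\begin{enumerate}[(1)]
\item All gaps are nonnegative, and the gaps inside $j$-blocks are zero.
\item Each reserve is $\eps(J+1-j)/J$, plus $\eps$ if the point has level at least $j$.
\item The points with phases are the crowded points and the points of level less than $j$. Crowded points are private. Other private points have savings $E$.
\item The last point of each $(J+1)$-block has allowance $1$ in the direction of that block. If both endpoints of a step have phases, its allowance is at least its cost. Otherwise its allowance is $1/2+4\eps$ or $1$.
\item Each active point $p$ has savings $E(1-\rho)^{g_j(p)}$. Active points in the same $B_j$-box have the same state.
\end{enumerate}
Since $\rho J=m$, active points always have savings $\Omega(1)$. The following lemma carries out one level.

\begin{lem}\label{lem:level}
Let $j\le J$. Any $j$-ready schedule can be turned into a $(j+1)$-ready schedule, keeping all existing phases, cells and captures, so that the following hold.
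\begin{enumerate}[(a)]
\item Each $j$-block, together with the load of its last point, stays within the range of coordinates that it occupied before. In particular, every point moves by $O(B_j)$.
\item A point that receives a cell of stage $(j,i)$ ends within $3\eps w_{j,i}$ of that cell.
\item A newly captured point ends within $O(w_{j,i})$ of a marked cell of some trap stage $(j,i)$.
\end{enumerate}
\end{lem}

We first explain how the lemma gives the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the first zone uniformly among the $mJ$ options, so that each point has a uniformly random type. Suppose that $p$ lies in heavy boxes at two or more scales for exactly $g$ levels. Then $p$ is crowded with probability at most $1/m+g/J$, and $g_1(p)\ge g-1$. Since $g\rho(1-\rho)^{g-1}\le1$,
\[
\mathbb E\big[\mathbf 1_{p\text{ crowded}}\,E(1-\rho)^{g_1(p)}\big]\le\frac Em+\frac E{\rho J}=2\eps .
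\]
Fix a choice for which the sum of $E(1-\rho)^{g_1(p)}$ over crowded points is at most $2\eps k$.

We now define a $1$-ready schedule. Make the crowded points private and give them these savings. Give all other points savings $0$. Give every point state $\eps$ and reserve $2\eps$. Let all allowances be $1/2+4\eps$, except for the boundedly many that must equal $1$, and let all gaps be zero. Start the $x$-coordinates at the left edge of the chosen zone, and the $y$-coordinates at $0$. Apart from the exceptional allowances, each $x$-load is $1/2+8\eps$ and the $y$-loads sum to at most $(1/2+9\eps)k$. So the schedule fits in $[0,N]^2$, and each strip lies in its zone up to an error independent of $k$.

Apply Lemma~\ref{lem:level} for $j=1,\dots,J$. Every point moves by $O(B_1)$ in total, so it remains well inside its widened zone. After level $j$ it moves by only $O(B_{j+1})=O(w_j/T)$. At the end, every point has phases and every active point has savings $E$. Hence each private point is captured or has a load of at least $E$.

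Round $X(p)$ and $Y(p)$ up to the nearest numbers $x(p)$ and $y(p)$ congruent to the phases of $p$. Consider an $x$-step $(p,p')$ of cost $c$. The number $x(p')-c$ is at least $X(p)$ and is congruent to the first phase of $p$. So $x(p')\ge x(p)+c$. The same holds for $y$-steps. By (b), a point with a cell now lies in the sheet of that cell. By (c), a captured point lies in the auxiliary sheet.

Any remaining point $p$ is private and has a load of at least $E$, say $b(p)\ge E$. Round $y(p)$ up further to a multiple of $D$, which puts $p$ in the auxiliary sheet. Then $y(p)<Y(p)+E$, so $p$ is still strictly below the next point. The case $a(p)\ge E$ is symmetric.

The coordinates are now weakly in the correct order, and only ties remain to be checked. Two points with equal $x$-coordinates are joined by $x$-steps of cost zero. So they share a cell, and they form an increasing pair of $\pi$ if $o=1$ and a decreasing pair if $o=-1$. Two points with equal $y$-coordinates likewise share a cell, and they form a decreasing pair if $o=1$ and an increasing pair if $o=-1$. Therefore no two points agree in both coordinates, and the tie-breaking rule orders each tied pair as in $\pi$. Thus $\sigma$ contains $\pi$.
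\end{proof}

\section{Few failures for random shifts}\label{sec:shifts}

From now on we work on Lemma~\ref{lem:level}. Fix $j$ and write $B=B_j$. We refer to $j$-blocks as \emph{blocks} and to $(j+1)$-blocks as \emph{microblocks}.

Throughout the level, the coordinate at which each block starts is held fixed. Increasing a load of $p$ by $c$, or inserting a gap $c$ after $p$, translates the later points of the block by $c$. We may also insert a gap before the first point of a block. In each case we say that the block \emph{grows} by $c$, which may be negative. To obtain (1) and (a), it suffices to arrange that no block grows overall, that gaps are inserted only at boundaries of microblocks, and that the total gap inserted at each place is nonnegative.

We will control growth in expectation and then use the following lemma.

\begin{lem}\label{lem:conc}
Suppose that each block has an associated random variable, and that all of them are functions of at most $2k/w_j$ independent choices. Suppose that changing one choice changes each variable by at most $Tw_j$. Then there is an outcome in which no variable exceeds its mean by more than $B/\Gamma_1$.
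\end{lem}

\begin{proof}
Let $K=k/B\ge T^5$, so that $w_j=k/K^4$. By McDiarmid's inequality, each variable is too large with probability at most $\exp(-K^2/(\Gamma_1T)^2)\le e^{-K}$. There are $2K$ blocks.
\end{proof}

When discussing a single stage $(j,i)$, we write
\[
w=w_{j,i},\qquad \Gamma=\Gamma_i,\qquad P=\Gamma w_j,\qquad P'=\Gamma^{14}w_j .
\]
So $P'$ is the period, and $P$ is a multiple of $w$ and of the periods of all earlier stages of this level. The cells form the torus $\Z_R^2$, where $R=P'/w=d^{O(1)}$.

For a lattice stage, let $r=\sqrt d$. A \emph{test} is a list of $r$ formal steps. Each has a direction and records whether its endpoints form an increasing or a decreasing pair. Each endpoint is either a cell of this stage or a fixed phase, and at least one endpoint is a cell. Given the symbols, each formal step has a cost, defined as before. The test \emph{fails} if the total cost exceeds $(1/2+2\eps)r$. It is \emph{spread} if no cell occurs in it more than $8(q+2)^2$ times.

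For a trap stage, let $r=\nu d^{12}$. A \emph{test} is a list of $r$ cells. It \emph{fails} if none of them is marked, and it is \emph{spread} if they are distinct. In both cases $r\le\nu^2$, and we can translate a test by adding an element of $\Z_R^2$ to all its cells.

\begin{lem}\label{lem:array}
The symbols or marks of each stage can be chosen so that, for every spread test, at most $\Gamma$ of its $R^2$ translates fail. In a trap stage, we can also ensure that at most a $2\eta$ fraction of the cells are marked.
\end{lem}

\begin{proof}
Choose the symbols independently and uniformly, or mark each cell independently with probability $\eta$. A formal step has expected cost $1/2$ if its endpoints are the same cell, and $(1+\eps)/2$ otherwise. So a spread test in a lattice stage fails with probability $\exp(-\Omega(\sqrt d))$, by McDiarmid's inequality. A spread test in a trap stage fails with probability $(1-\eta)^r\le e^{-d}$. Both probabilities are at most $R^{-3}$.

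Each translate of a test shares a cell with fewer than $4r^2$ others. So the translates can be split into $4r^2$ classes, within each of which the failures are independent. If more than $\Gamma$ translates fail, then some class has $h=\lceil\Gamma/(4r^2)\rceil\ge\nu^5$ failures. This has probability at most $4r^2(R^2\cdot R^{-3})^h$. There are at most $R^{5r}$ tests, so with probability greater than $1/2$ this happens for none of them. The bound on marked cells holds with probability at least $1/2$, by Markov's inequality.
\end{proof}

The \emph{frames} of the stage are the $x$-intervals and $y$-intervals of length $\Gamma^{12}w_j$. Each stage begins with a \emph{random shift}. Put $H=\Gamma^{10}$, and choose $h_F\in\{0,\dots,H-1\}$ independently and uniformly for each frame $F$. Insert a gap $h_FP$ before $F$ and a gap $(H-h_F)P$ after it. This translates $F$ by $h_FP$ plus a deterministic multiple of $P$, and each block grows by $B/\Gamma$.

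\begin{lem}\label{lem:shift}
Consider a test in which each occurrence of a cell is attached to a point of $\pi$, and is translated along with that point by the random shift. The probability that the resulting test is spread and fails is at most $\Gamma^{-18}/2$.
\end{lem}

\begin{proof}
Suppose that the attached points lie in $f$ different $x$-frames and $f'$ different $y$-frames, so that $f,f'\le2r$. Call two outcomes of these $f+f'$ choices equivalent if they differ by one constant on the $x$-frames and one constant on the $y$-frames. By normalising the smallest choice in each direction to zero, we see that there are at most $ff'H^{f+f'-2}$ classes. As $HP<P'$, the outcomes in one class translate a single test by distinct elements of $\Z_R^2$. By Lemma~\ref{lem:array}, the probability in question is at most $4r^2\Gamma/H^2\le\Gamma^{-18}/2$.
\end{proof}

\section{Paying for the growth of savings}\label{sec:tasks}

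We begin the level by lowering all reserves to the values required for level $j+1$. A block with $n_j$ points of level $j$ shrinks by
\begin{equation}\label{eq:budget}
\eps B/J+\eps n_j .
\end{equation}
Next, we divide the savings of each active point for which $j$ is good by $1-\rho$. This adds at most $\rho E$ per point, which can be far more than \eqref{eq:budget} allows. We make up the difference by borrowing against the savings of points that we intend to capture.

Consider a $y$-block, and let $A$ be the set of its active points for which $j$ is good. Choose two scales $w'<w''$ of level $j$ such that the set $Z$ of points of $A$ lying in heavy boxes at both scales has $|Z|\ge|A|/m^2$. Split the block into $y$-intervals of length $n=\nu w'$, called \emph{bands}. A band is \emph{rich} if it has at least $n/d$ points of $Z$.

An \emph{atom} is a $w'$-box with at least $w'/d^3$ points of $Z$. Atoms are heavy and lie in strips whose level is not $j$. All active points of an atom belong to $Z$. A $w''$-box is \emph{usable} if its atoms contain at least $w''/d^3$ points of $Z$. Usable boxes are also heavy.

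A band contains at most $dn/w'$ heavy $w'$-boxes, so at most $n/d^2$ of its points in $Z$ lie outside atoms. In the same way, at most $n/d^2$ of them lie in atoms of boxes that are not usable. Hence a rich band has at least $n/(2dw'')$ usable boxes. For each rich band, fix a family of at least $n/(2d^2w'')$ usable boxes lying in distinct $y$-intervals of length $w''$.

We now choose boxes at random so that their $x$-intervals are disjoint. Each $x$-interval of length $w_{j,1}$ independently picks a uniformly random scale $u$ of level $j$. Each $x$-interval of length $u$ inside it then \emph{chooses} at most one of its heavy $u$-boxes, each with probability $1/d$. So every heavy box at a scale of level $j$ is chosen with probability $1/(md)$.

If at least a $1/(2md)$ fraction of the family of a rich band is chosen, then we make the band a \emph{task}, independently with probability $1/d$. The chosen members of its family are the \emph{boxes of the task}, and there are at least $n/(4md^3w'')$ of them. A random variable in $[0,1]$ with mean $\mu$ is at least $\mu/2$ with probability at least $\mu/2$. So each rich band becomes a task with probability between $1/(2md^2)$ and $1/d$.

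For each task we do two things.
\begin{itemize}
\item We insert a negative gap $-w'/d^4$, called its \emph{debt}, after the band.
\item We make every uncrowded point of level $j$ in the band private, give it savings $E$, and set the allowances of the $y$-steps containing it to $1$.
\end{itemize}
The second operation adds at most $E+2$ per point, and it preserves (4). Indeed, an $x$-step containing such a point either has allowance $1$ or stays inside one strip. In the latter case its other endpoint is private or has no phases yet.

\begin{lem}\label{lem:tasks}
The tasks can be chosen so that the increase in savings and the two operations above make each $y$-block grow by at most $\eps n_j+O(B/(dJ))$.
\end{lem}

\begin{proof}
The second operation contributes at most $(E+2)n_j/d\le\eps n_j$ in expectation. There are at least $(|Z|-B/d)/n$ rich bands, and the expected debt of each is at least $w'/(2md^6)=n\rho d/(2m)$. So the remaining expected growth is at most
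\[
\rho E|A|-\frac{\rho d}{2m}\max\left\{\frac{|A|}{m^2}-\frac Bd,\,0\right\}.
\]
This is negative if $|A|\ge2m^2B/d$, and is at most $2m^2E\rho B/d=O(B/(dJ))$ otherwise.

The choices made in one $x$-interval of length $w_{j,1}$ concern at most $md\nu$ heavy boxes, and so affect at most that many bands. Each band contributes $O(\nu^2w_j)$ in absolute value. The result follows from Lemma~\ref{lem:conc}, since $\Gamma_1\ge dJ$.
\end{proof}

The savings in a task total $\Omega(n/d)$, which exceeds its debt. No negative gaps other than debts will occur. So, throughout the lattice stages, two points of a block that lie outside tasks differ in the corresponding coordinate by at least $\eps$ times their difference in position or value.

\section{Placing uncrowded points on lattices}\label{sec:lattice}

We now run the lattice stages $(j,1),\dots,(j,m)$ in order. Fix one of them, and use the notation of Section~\ref{sec:shifts}. The \emph{new} points are the points of type $(j,i)$ that are not private. They lie outside tasks, and their $w$-boxes are not heavy. After the random shift, we assign to each new point the cell containing its coordinates.

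A step is \emph{due} if it has allowance $1/2+4\eps$, has a new endpoint, and has phases at both ends after this assignment. Which steps are due does not depend on the shift. By (4), a due step lies inside a microblock. In particular, no due $y$-step lies in a task.

Go through the microblocks of each frame in order, and end a \emph{chunk} as soon as it contains at least $\eps w$ due steps in the direction of the frame. Such a \emph{complete} chunk has at most $2\eps w$ due steps. The rest of the frame forms an incomplete chunk. Replace the allowance of every due step by its cost. Let $\delta$ be the resulting growth of a chunk, so that $|\delta|\le2\eps w$. Call a complete chunk \emph{bad} if $\delta>0$. After each bad chunk insert a gap $P'-\delta$, and after every other chunk insert a gap $-\delta$. For an incomplete chunk this may be negative, but it is added to the gap of at least $P$ that follows the frame.

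These changes restore (4). They move every point by at most $2\eps w$ modulo $P'$, and a block grows by $P'$ for each of its bad chunks.

\begin{lem}\label{lem:lattice}
The shift can be chosen so that each block grows by $O(B/\Gamma_1)$ during the stage.
\end{lem}

\begin{proof}
Consider a complete chunk with $t\ge\eps w$ due steps. Say that two of them \emph{conflict} if they have new endpoints in a common $w$-box. Each step conflicts with fewer than $4w/d$ steps. So, before the shift, we can greedily extract disjoint conflict-free sets of $r=\sqrt d$ steps until at most $4rw/d\le\eps t$ steps remain. Each set defines a test. A new endpoint contributes its cell, and any other endpoint contributes its phase. If at most $\eps t/r$ of these tests fail, then the total cost in the chunk is at most $(1/2+2\eps)t+2\eps t$. So a bad chunk has more than $\eps^2w/r$ failed tests.

We next show that each test is almost always spread. The earlier stages of this level inserted $O(\Gamma^{12})$ gaps of size $O(P)$ into any one frame. So the coordinates in a frame span $O(\Gamma^{13}w_j)<P'/2$. Hence new points that share an $x$-frame, a $y$-frame and a cell lie in the same square of side $w$. By the last paragraph of Section~\ref{sec:tasks}, their positions and values differ by less than $qw$. They therefore lie in at most $(q+2)^2$ different $w$-boxes, and account for at most $2(q+2)^2$ occurrences of this cell in the test.

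It follows that if the test is not spread, then some cell receives its endpoints from more than four pairs of frames. These endpoints come from three different $x$-frames or from three different $y$-frames. Three given points in different $x$-frames land in the same column of the torus with probability at most $H^{-2}$, and similarly for rows. So the test is not spread with probability at most $2(2r)^3H^{-2}\le\Gamma^{-18}/2$. By Lemma~\ref{lem:shift}, it fails with probability at most $\Gamma^{-18}$.

Charge $P'r/(\eps^2w)$ to each failed test. The total charge in a block bounds the growth caused by its bad chunks. A block has at most $B/r$ tests, so the expected charge is at most $B\Gamma^{-4}/\eps^2$. One frame meets at most $4\Gamma^{12}w_j$ tests, so changing its shift changes the charge by at most $Tw_j$. Now apply Lemma~\ref{lem:conc}, and add the growth $B/\Gamma$ caused by the shift itself.
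\end{proof}

These stages do not change any load in a task, and insert no gap in its interior. They also insert no gap in the interior of the $x$-interval of a box of a task. This is because frames are unions of such intervals, and complete $x$-chunks occur only in strips of level $j$.

\section{Steering crowded points into traps}\label{sec:traps}

It remains to repay the debts. We run the trap stages $(j,m+1),\dots,(j,2m)$ in order, and treat each task in the stage for which $w=w'$. The main point is that a task can reach many cells at very little cost. Fix a representative point in each atom.

\begin{lem}\label{lem:moves}
At the start of its stage, each task has $r=\nu d^{12}$ possible \emph{moves} with the following properties.
\begin{enumerate}[(i)]
\item A move changes the states of the active points in some atoms of one box of the task. The changes are constant on each atom and have absolute value at most $\eps/2$. They preserve the total $x$-load and change the total $y$-load by $O(w/d^4)$.
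\item A move has a \emph{target} atom in the same box, whose states it does not change. Its \emph{destination} is the cell that contains the representative of the target after the move.
\item The $r$ destinations are distinct, whatever the outcome of the shift.
\end{enumerate}
\end{lem}

Before proving this, we complete the level.

\begin{proof}[Proof of Lemma~\ref{lem:level}]
In a trap stage, the destinations of each task form a spread test, attached to the representatives of the targets. By Lemma~\ref{lem:shift}, this test fails with probability at most $\Gamma^{-18}$. If it fails, we insert a gap $P'$ after the task, which cancels its debt.

If the test does not fail, we perform one move whose destination is marked. We declare the active points of its target captured, and set their savings to zero. This releases $\Omega(w/d^3)$. So the total $y$-load of the task decreases by $\Omega(w/d^3)-O(w/d^4)\ge w/d^4$. We insert a gap equal to this decrease after the task. This cancels the debt, and the block does not grow. An atom has diameter $O(w)$ and releases $O(w)$, so the captured points lie within $O(w)$ of a marked cell.

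Modulo $P'$, these operations change $x$-coordinates only in the $x$-interval of one box of the task, and change $y$-coordinates only in the task. Different tasks are disjoint bands, and their boxes have disjoint $x$-intervals. So the operations for different tasks do not interfere with each other.

The expected growth of a block due to failed tests is at most $(B/w_j)\Gamma^{-18}P'=B\Gamma^{-4}$. Each frame is involved in the tests of at most $\Gamma^{12}$ tasks, so its shift affects this growth by at most $\Gamma^{12}P'\le Tw_j$. By Lemma~\ref{lem:conc}, we can choose the shift so that each block grows by $O(B/\Gamma_1)$ during the stage.

Together with Lemmas~\ref{lem:tasks} and~\ref{lem:lattice}, this shows that each block grows by at most $\eps n_j+O(B/(dJ))$ after the reserves are lowered. For large $d$, this is less than \eqref{eq:budget}. All debts have been cancelled, and all gaps were inserted at boundaries of microblocks. This proves (a), and condition (1) for level $j+1$. Conditions (2), (3) and (4) hold by construction. So does (5), because states were changed by a common amount on the active points of an atom, and an atom is a union of $B_{j+1}$-boxes.

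For (b), consider a point that received a cell in stage $(j,i)$. All later shifts in this level are multiples of the period of that stage, as are the extra lengths inserted for bad chunks and failed tasks. Modulo this period, the lattice stages move the point by at most $\sum_{i'=i}^m2\eps w_{j,i'}\le3\eps w_{j,i}$. The trap stages do not move it at all, since it lies in a strip of level $j$ and outside every task. In the same way, a captured point does not move, modulo the period of its stage, after its capture. This proves (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moves}]
Fix a box of the task. None of its states has been changed during this level. So by (5), all its active points have the same state $s$.

The box contains at least $w''/(d^3w)$ atoms, with at most $d$ in any interval of length $w$. Greedily select atoms so that any two of them are at least $d$ intervals of length $w$ apart, in both directions. Each selected atom rules out fewer than $4d^2$ atoms. So we obtain
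\[
M_0\ge\frac{w''}{4d^5w}\ge\frac{d^{595}}4
\]
atoms. From now on we use only these. There are no gaps in the interior of the task, or of the $x$-interval of the box. So any two representatives differ by at least $\eps(d-1)w$ in both coordinates.

\head{The basic move.} Let $\mathcal L$ and $\mathcal R$ be sets of at least $M$ atoms each, and let $U$ be a positive integer with $U^2d^7\le M$. Consider a set of targets that all lie to the right of $\mathcal L$ and to the left of $\mathcal R$. Suppose that each of $\mathcal L$ and $\mathcal R$ lies either below all the targets or above all of them. Let $n_{\mathcal L},n_{\mathcal R}\ge Mw/d^3$ be the numbers of active points in $\mathcal L$ and $\mathcal R$.

For $t\in\{2w,4w,\dots,2Uw\}$, increase the state of each active point of $\mathcal L$ by $t/n_{\mathcal L}$, and decrease the state of each active point of $\mathcal R$ by $t/n_{\mathcal R}$. These changes are at most $2Ud^3/M\le\eps/2$, and they preserve the total $x$-load. By Taylor's theorem, the $y$-load of $\mathcal L$ changes by
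\[
t\Psi'(s)+O(t^2/n_{\mathcal L})=t\Psi'(s)+O(w/d^4).
\]
Similarly, that of $\mathcal R$ changes by $-t\Psi'(s)+O(w/d^4)$. So (i) holds. Each target is displaced by
\[
\big(t,\ \kappa t+O(w/d^4)\big),\qquad\text{where }\kappa=\Psi'(s)\big(\mathbf 1_{\mathcal L\text{ is below}}-\mathbf 1_{\mathcal R\text{ is below}}\big).
\]

Call the set of targets \emph{transversal} if it is increasing and $\kappa\le0$, or decreasing and $\kappa\ge0$. We claim that $h$ transversal targets reach $hU$ different squares of the grid. For a single target, different values of $t$ give different columns. Now suppose that a target $c$ with parameter $t$ and a target $c'$ with parameter $t'$ reach the same square, where $c$ lies to the left of $c'$. Comparing $x$-coordinates gives $t>t'$. The difference between their new $y$-coordinates is
\[
\big(Y(c')-Y(c)\big)-\kappa(t-t')+O(w/d^4).
\]
By transversality, the first two terms do not have opposite signs. So the difference exceeds $w$ in absolute value, a contradiction.

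\head{Finding transversal targets.} Split the $M_0$ atoms by position into left, middle and right thirds. The median heights of the two outer thirds cut the middle third into three parts. Let $\mathcal C$ be the largest part, so that $|\mathcal C|\ge M_0/10$. Then there are sets $\mathcal L_0$ in the left third and $\mathcal R_0$ in the right third, each with at least $M_0/7$ atoms, and each lying entirely above or entirely below $\mathcal C$.

Put $\Delta=d^{200}$. Sort $\mathcal C$ by height and cut it into consecutive groups of $\Delta$ atoms, discarding any remainder. Keep the even-numbered groups, of which there are at least $M_0/(30\Delta)$. For each of them we distinguish two cases.

\head{Case 1:} The group contains a monotone sequence of $d^{160}$ atoms. Use the outer thirds of this sequence as $\mathcal L$ and $\mathcal R$, and its middle third as targets, with $U=d^{70}$. If the sequence increases then $\kappa=\Psi'(s)\le0$. If it decreases then $\kappa=-\Psi'(s)\ge0$. So the targets are transversal, and they reach at least $d^{230}/4$ squares.

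\head{Case 2:} There is no such sequence. By the Erd\H{o}s--Szekeres theorem, the group contains both an increasing and a decreasing sequence of $d^{40}$ atoms. Use $\mathcal L_0$ and $\mathcal R_0$, with $U=\Delta$. One of the two sequences is transversal, and it reaches $d^{240}$ squares.

\medskip
In both cases, the group reaches at least $\Delta d^{29}$ squares, using displacements of size $O(\Delta w)$. Do this in every box of the task. These boxes lie in distinct $y$-intervals, and directly below each kept group there is a discarded group of vertical extent $\Omega(d\Delta w)$. So different groups reach different rows of the grid. In total, the number of squares reached is at least
\[
\frac{n}{4md^3w''}\cdot\frac{w''}{4d^5w}\cdot\frac1{30\Delta}\cdot\Delta d^{29}=\frac{\nu d^{21}}{480m}\ge r .
\]
Keep one move for each of $r$ of these squares.

Finally, the task lies in a single $y$-frame, and its squares span a height of $O(n)<P'/2$. The squares reached by one group move with a single $x$-frame, and span a width of $O(w'')<P'/2$. So they belong to distinct cells after any shift, which proves (iii).
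\end{proof}

\section{Concluding remarks}

Combining Theorem~\ref{thm:main} with~\cite{CKS} gives
\[
(1.000076/e^2)k^2\le\spn(k)\le(1/4+o(1))k^2
\]
for large $k$. We have not determined the asymptotics of $\spn(k)$, and we do not know whether $\spn(k)/k^2$ converges. Our error term decays very slowly, and the construction is of no use for small $k$. It also says nothing about Alon's conjecture itself, since we rely on periodicity to repair bad chunks without disturbing the rest of the embedding.

The constant $1/4$ enters only through the lattices, in which a step has average cost about $1/2$ regardless of the local structure of $\pi$. The arguments of Sections~\ref{sec:tasks} and~\ref{sec:traps} do not depend on this value. It would therefore be very interesting to know whether some other random periodic point set does strictly better than the rotated lattice on every well-spread pattern. The difficulty is that such a pattern may consist of bounded clusters of any shape, such as short monotone runs, and one point set must handle all of these shapes at once. If this is impossible, then $1/4$ is a natural candidate for the true constant.

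\end{document}
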